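# Ordinary Multiple Points and Vanishing Cycles Modulo Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X_0,\mathbf 0)$ be a singular complex analytic germ, of any dimension and codimension, whose projectivized tangent cone is smooth and connected. We prove that a one-parameter deformation of $X_0$ is Whitney equisingular if and only if its nearby fiber is acyclic with $\mathbb Z/2$ coefficients. In particular, such a deformation cannot smooth the singular point, split it, or lower its multiplicity. The statement fails for coefficient fields of every other characteristic. We also prove that a $\mathbb Z/2$-acyclic affine variety which is smooth at infinity is a cone.

## §0. Introduction

In [FdB-K], Fernández de Bobadilla and Kollár ask when a family with no vanishing cycles must be topologically trivial. Zariski's multiplicity question, in its version for families, asks whether such a family is equimultiple.

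For isolated hypersurface singularities, much is known. The singular point cannot split, by a theorem of Gabrielov, Lazzeri and Lê (see [Lê], and [G-L-N] for ambient spaces of maximal rectified homological depth). Equimultiplicity was proved for homogeneous polynomials in [G-K], for quasihomogeneous ones in [G] and [OS], and in general in [FdB-P]. For Gorenstein surfaces there is Laufer's simultaneous resolution theorem [Lau], and [FdB-K] shows that a normal surface singularity has no $\mathbb Z$-acyclic smoothing. There are also negative results: equimultiplicity fails for space curves [B-G], and a homology fiber bundle with non-isolated singularities need not be a topological fiber bundle [C-K-S-W].

In arbitrary dimension and codimension, both questions have, to our knowledge, been open even for the cone over a projective manifold. Such a cone need not be a complete intersection, Gorenstein, Cohen–Macaulay or normal, and its vanishing cohomology may lie in several degrees.

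In Theorem 2.4, we answer both questions for these cones, and more generally for all ordinary multiple points. The proof rests on a parity statement, Proposition 2.1: a Lefschetz thimble is never zero modulo $2$, even when its vanishing cycle is. We do not settle the questions for arbitrary isolated singularities; see §4.

## §1. Covers, Cones, and Tangent Hyperplanes

**All homology and cohomology has $\mathbb Z/2$ coefficients unless we say otherwise.** We write $B_\epsilon$ for the closed ball of radius $\epsilon$ about the origin of $\mathbb C^N$, and $H_\infty=\mathbb P^N-\mathbb C^N$. A subvariety of $\mathbb C^N$ is a *cone* if it is a union of lines through some point, not necessarily the origin.

**Definition 1.1.** A germ $(X_0,\mathbf 0)\subseteq\mathbb C^N$ is an *ordinary point* of dimension $n$ and multiplicity $d$ if its projectivized tangent cone $Y$, with its scheme structure, is smooth and connected of dimension $n-1$ and degree $d$. It is an *ordinary multiple point* if $d\geqslant2$.

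We write $C$ for the reduced affine cone over $Y$. If $d\geqslant2$, then $\operatorname{Sing}C=\{\mathbf 0\}$.

**Definition 1.2.** A *deformation* of $X_0$ is a reduced germ $\mathcal X\subseteq\mathbb C^N\times\mathbb C$ of pure dimension $n+1$ whose scheme-theoretic fiber over $t=0$ is $X_0$. Here $t$ is the last coordinate, and we write $X_t$ for the fibers. The *nearby fiber* is $X_t\cap B_\epsilon$, for $0<|t|\ll\epsilon\ll1$.

We allow $X_0$ to have an embedded point at the origin, and we assume nothing about the singular points of $X_t$. The cohomology of the nearby fiber is the stalk cohomology of the nearby cycles of $t$, so it is independent of the coordinates.

### Branched Covers

Fix a linear surjection $x:\mathbb C^N\to\mathbb C^n$. Let $Z$ be an effective analytic $n$-cycle which is finite of degree $d$ over an open subset of $\mathbb C^n$. Its *canonical polynomial* is
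$$P_Z(\xi,v,x)=\prod_{z\in Z,\ x(z)=x}\big(v-\xi(z)\big),$$
where $\xi$ is a linear form on $\mathbb C^N$, $v\in\mathbb C$, and points are repeated according to multiplicity. It is polynomial in $(\xi,v)$, holomorphic in $x$, and determines $Z$.

We use the following standard facts (see [C] and [B-M]).

**Lemma 1.3.**

*i) If the $P_{Z_j}$ converge locally uniformly, then the limit is $P_Z$ for a cycle $Z$ of the same kind, and $Z_j\to Z$ as cycles.*

*ii) Near a point at which $Z$ is smooth with coefficient $1$, the $Z_j$ are eventually smooth with coefficient $1$, and converge to $Z$ in the $C^\infty$ sense.*

*iii) If the canonical polynomials depend holomorphically on parameters, then, near such a point, the cycles form a smooth holomorphic family.*

For ii) and iii), project locally onto the tangent space of $Z$. The projection has degree $1$ on the nearby cycles, so they are graphs.

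We say that an irreducible variety $W\subseteq\mathbb C^N$, with closure $V\subseteq\mathbb P^N$, is *smooth at infinity* if $V$ is smooth along $V\cap H_\infty$ and is transverse to $H_\infty$. In that case $\operatorname{Sing}V$ misses a hyperplane, and so is finite.

**Lemma 1.4.** *Let $W$ be an effective algebraic $n$-cycle in $\mathbb C^N$, $n\geqslant1$, with closure $V$. Suppose that $V\cdot H_\infty$ is a connected manifold $Y$ with coefficient $1$. Then $W$ is reduced, irreducible, and smooth at infinity.*

*Proof.* Every component of $V$ contributes to $V\cdot H_\infty$, so $V$ is reduced and irreducible. The affine cone over $V$ is the total space of the family $sW$, $s\in\mathbb C$, whose member at $s=0$ is the cone $C$ over $Y$. Choose $x$ so that $C\cap\ker x=\{\mathbf 0\}$, and apply Lemma 1.3.iii along $C-\{\mathbf 0\}$. ∎

### Tangent Hyperplanes

Let $V\subsetneq\mathbb P^N$ be irreducible. Its conormal variety is irreducible of dimension $N-1$, and maps onto the dual variety $V^\vee$. The *defect* of $V$ is $\delta=N-1-\dim V^\vee$. We need two classical consequences of reflexivity (see [K] and [E]).

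**Theorem 1.5.** *The fiber of the conormal variety over a general point of $V^\vee$ is a reduced linear space of dimension $\delta$. If every hyperplane in $V^\vee$ contains a point $p$, then $V$ is a cone with vertex $p$.*

## §2. Thimbles Modulo Two

Let $M\subseteq\mathbb P^N$ be a projective variety of pure dimension $m\geqslant1$ with finitely many singular points. Let $T$ be the closure of the zero set of a non-constant affine function $g$ on $\mathbb C^N$. We assume:

a) $T$ and $H_\infty$ miss $\operatorname{Sing}M$, and both $H_\infty$ and $T\cap H_\infty$ are transverse to $M$;

b) $M\cap T$ has exactly one singular point $q$, which is a non-degenerate critical point of $g|_M$.

Let $\beta:\widetilde M\to M$ be the blow-up along $A=M\cap T\cap H_\infty$. Its exceptional divisor is $E=A\times\mathbb P^1$, and $g$ extends to a morphism $\widetilde g:\widetilde M\to\mathbb P^1$. Counting the singular points of $M$ as critical points, we also assume:

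c) the interval $(0,\infty)$ contains no critical value of $\widetilde g$.

Let $\Theta\subseteq\widetilde M$ be the Lefschetz thimble of $q$ over $[0,\infty]$ (see [Lam]), constructed using a parallel transport which preserves $E$. It is a closed $m$-disk which misses $E$. Thus we may also regard it as a disk in $M$, with boundary in $Y_\infty=M\cap H_\infty$. Put $M'=M-\operatorname{Sing}M$.

**Proposition 2.1.** *The interior of $\Theta$ is non-zero in the Borel–Moore group $H_m^{BM}(M'-Y_\infty)\cong H^m(M'-Y_\infty)$.*

*Proof.* Suppose that it is zero, and consider the exact sequence
$$H_m(Y_\infty)\to H_m^{BM}(M')\to H_m^{BM}(M'-Y_\infty)\to H_{m-1}(Y_\infty).$$
It shows that $\partial\Theta=\partial c$ for a chain $c$ in $Y_\infty$, and that we may adjust $c$ by a cycle so that $\Theta+c$ is zero in $H_m^{BM}(M')$.

Identify $Y_\infty$ with $\widetilde g^{-1}(\infty)$. Then $\Sigma=\Theta+c$ is a compact cycle in the manifold $\widetilde M'=\beta^{-1}(M')$. We calculate $\Sigma\cdot\Sigma$ in two ways.

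First, use parallel transport to slide the end of $\Sigma$ from $\infty$ to $1$. Then rotate the segment $[0,1]$ through a small angle $\theta$. This gives a homologous cycle $\Sigma'$ lying over $e^{i\theta}[0,1]$. The cycles $\Sigma$ and $\Sigma'$ can meet only over $0$, and hence only at $q$. In Morse coordinates at $q$, they are $\mathbb R^m$ and $e^{i\theta/2}\mathbb R^m$. Therefore,
$$\Sigma\cdot\Sigma=1.\tag{$\dagger$}$$

Second, let $s\in H_c^m(\widetilde M')$ be dual to $\Sigma$. Let $\iota:E\to\widetilde M'$ be the inclusion and $\pi:E\to A$ the projection. By the blow-up formula,
$$s=\beta^*a+\iota_*\pi^*y,\qquad a=\beta_*s\in H_c^m(M'),\quad y\in H^{m-2}(A).$$
By the choice of $c$, the image of $a$ in $H^m(M')$ is zero. Hence $a^2=0$ in $H_c^{2m}(M')$. The normal bundle of $E$ has degree $-1$ on the fibers of $\pi$, and so
$$\Sigma\cdot\Sigma=\int s^2=\int_Ay^2.$$

Let $F$ be a smooth fiber of $\widetilde g$ over a point outside $[0,\infty]$. It meets $E$ transversely in a copy of $A$; write $i:A\to F$ for the inclusion. Both $s$ and $\beta^*a$ restrict to zero on $F$. Therefore $i_*y=0$ in $H^m(F)$.

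The normal bundle of $A$ in $F$ is the restriction of $\mathcal O(1)$. Thus the total Stiefel–Whitney class $w(A)$ is restricted from $F$. So is the total Wu class $\operatorname{Sq}^{-1}w(A)$. Write its component of degree $m-2$ as $i^*\nu$. As $A$ is a closed manifold of real dimension $2(m-2)$, Wu's formula [M-S, §11] gives
$$\int_Ay^2=\int_A i^*\nu\cdot y=\int_F\nu\cdot i_*y=0.$$
(If $m=1$, then $A$ is empty and there is nothing to calculate.) This contradicts $(\dagger)$. ∎

If the defect of a variety is positive, a general pencil on it has no thimbles. We therefore take a thimble in a linear section and extend its class. For smooth varieties, the relation between the defect and the topology of hyperplane sections goes back to Landman; see [K] and [L-S]. What we need is the following statement, which allows singular points and ensures that the class survives their removal.

**Theorem 2.2.** *Let $W\subseteq\mathbb C^N$ be irreducible of dimension $n\geqslant1$, smooth at infinity, and not a cone. Let $\delta$ be the defect of its closure $V$, and put $m=n-\delta$. Then $m\geqslant1$, and the restriction map*
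$$H^m(W)\longrightarrow H^m(W-\operatorname{Sing}W)$$
*is non-zero.*

*Proof.* *Step 1: the pencil.* Call a hyperplane $T\in V^\vee$ *good* if it misses $\operatorname{Sing}V$, and the fiber $\Lambda_T$ of the conormal variety over $T$ is a reduced linear $\delta$-plane not contained in $H_\infty$.

A general $T$ is good. This follows from Theorem 1.5, because $\operatorname{Sing}V$ is a finite subset of $\mathbb C^N$, $W$ is not a cone, and the part of the conormal variety lying over $H_\infty$ is a proper closed subset.

As $H_\infty\notin V^\vee$, projection from the point $H_\infty$ of the dual space is finite on $V^\vee$. So we may choose $T\in V^\vee$ such that every member of the pencil $\langle T,H_\infty\rangle$ which lies in $V^\vee$ is good. There are finitely many such members. The axis $T\cap H_\infty$ fails to be transverse to $V$ exactly at those of its points where one of these members is tangent to $V$. This set has dimension at most $\delta-1$.

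Put $\Lambda=\Lambda_T$, and let $\ell$ be a local equation of $T$ on $V$. The ideal $I$ of $\Lambda$ in $V$ is generated by $\ell$ and its partial derivatives. Since $\Lambda$ is smooth, $\ell\in I^2$. By Nakayama's lemma the derivatives alone generate $I$, so the Hessian of $\ell$ is non-degenerate in the $m$ directions normal to $\Lambda$. If $m$ were $0$, then $V=\Lambda$ would be linear and $W$ would be a cone. Thus $m\geqslant1$.

Let $L$ be a general linear subspace of codimension $\delta$, with $L=\mathbb P^N$ if $\delta=0$. Put $M=V\cap L$, and let $g$ be an affine equation of $T$. By Bertini's theorem, a) and b) hold, with $\{q\}=\Lambda\cap L$, and $\operatorname{Sing}M=L\cap\operatorname{Sing}V$.

The map $g:W\to\mathbb C$ is a locally trivial fibration outside a finite subset of $\mathbb C$ [V]. After multiplying $g$ by a constant, we may assume that $(0,\infty)$ avoids this subset and that c) holds.

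*Step 2: a class on $W$.* Choose homogeneous coordinates $(e,u)=(e_0,\dots,e_\delta,u_1,\dots,u_{N-\delta})$ such that $\Lambda=\{u=0\}$ and $H_\infty=\{e_0=0\}$. Then $g=\ell(u)/e_0$ for a linear form $\ell$. Let
$$\mathbb D=\{e\in\mathbb C^{\delta+1}:\ |e|=1,\ e_0\in\mathbb R_{\geqslant0}\}.$$
This is a closed disk of real dimension $2\delta$. Each point of $W$ has a unique representative $(e,u)$ with $e\in\mathbb D$ and $e_0>0$.

For $e\in\mathbb D$, the set $V_e=\{u:[e:u]\in V\}$ is smooth of dimension $m$ at $u=0$, and $\ell|_{V_e}$ has a non-degenerate critical point there. As $\mathbb D$ is compact and contractible, the Morse lemma with parameters gives $\eta>0$ and coordinates $w$ on $V_e$, valid for $|w|\leqslant\eta$ and smooth in $e$, in which $\ell=w_1^2+\dots+w_m^2$. Define
$$S=\{(e,w):\ e_0>0,\ w\in\mathbb R^m,\ |w|^2<\eta^2e_0\}.$$
On $S$ we have $g=|w|^2/e_0\in[0,\eta^2)$. The set $S$ is a submanifold of real codimension $m$ in the smooth part of $W$. It is closed in $W\cap\{|g|<\eta^2\}$, because $w$ stays in the compact ball $|w|\leqslant\eta$. It therefore defines a class of degree $m$ on $W\cap\{|g|<\eta^2\}$, with support in $g^{-1}[0,\eta^2)$.

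Since $g$ is a locally trivial fibration over a neighborhood of $(0,\infty)$, this class extends uniquely to a class
$$\alpha\in H^m_{g^{-1}[0,\infty)}(W).$$

*Step 3: the class is non-zero.* Restrict $\alpha$ to $W\cap L=M-Y_\infty$. The map $\widetilde g$ is proper, is a submersion on $E$, and has $q$ as its only critical point over $[0,\infty)$. Hence $H^m_{g^{-1}[0,\infty)}(W\cap L)$ is the vanishing group of the Morse point $q$. It is $\mathbb Z/2$, generated by the dual of the interior of $\Theta$.

Let $\Theta^-\subseteq W\cap L$ be a small thimble of $q$ over the negative real axis. It meets $S$ only at $q$. The intersection is transverse, since the Hessian of $\operatorname{Re}g$ is negative definite on $T_q\Theta^-$ and positive semi-definite on $T_qS$. Thus $\alpha$ takes the value $1$ on $(\Theta^-,\partial\Theta^-)$, and its restriction is the generator.

By Proposition 2.1, the image of $\alpha$ in $H^m(W)$ is non-zero on $M'-Y_\infty$. This set is contained in $W-\operatorname{Sing}W$. ∎

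**Corollary 2.3.** *An irreducible affine variety of positive dimension which is smooth at infinity and $\mathbb Z/2$-acyclic is a cone.* ∎

We can now prove the main result.

**Theorem 2.4.** *Let $\mathcal X$ be a deformation of an ordinary multiple point of multiplicity $d$. The following are equivalent:*

*1) the nearby fiber is $\mathbb Z/2$-acyclic;*

*2) there is a holomorphic section $\sigma$ through the origin such that $X_t$ has an ordinary point of multiplicity $d$ at $\sigma(t)$, $X_t$ is smooth elsewhere, and $(\mathcal X-\operatorname{im}\sigma,\ \operatorname{im}\sigma)$ satisfies the Whitney conditions;*

*3) the germ $\mathcal X$ is topologically trivial over the $t$-line.*

*When these hold, blowing up the section resolves all of the fibers simultaneously.*

*Proof.* That 2) implies 3) is Thom's first isotopy lemma. A topologically trivial family has no vanishing cycles, so 3) implies 1). We prove that 1) implies 2).

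Choose $x:\mathbb C^N\to\mathbb C^n$ with $C\cap\ker x=\{\mathbf 0\}$. Then $(x,t)$ is finite of degree $d$ on $\mathcal X$. Expand the canonical polynomial of $X_t$ as
$$P(\xi,v,x,t)=\sum_{k,b\geqslant0}P_{k,b}(\xi,v,x)\,t^b,$$
where $P_{k,b}$ is homogeneous of degree $k$ in $(v,x)$. The canonical polynomial of $r^{-1}X_t$ is
$$\sum_{k,b}r^{k-d}\,t^b\,P_{k,b}.\tag{$*$}$$
As $r\to0$, the cycles $r^{-1}X_0$ converge to $C$. Hence $P_{k,0}=0$ for $k<d$, and $P_{d,0}=P_C$.

*The section.* We center the family by the Tschirnhaus, or maximal contact, construction. For a linear form $\xi$, and a partial derivative $D$ of order $d-1$ in $(v,x)$, put
$$h_{\xi,D}(z,t)=(DP)\big(\xi,\xi(z),x(z),t\big).$$
Then $h_{\xi,D}(z,0)$ vanishes at the origin and has linear part
$$\lambda_{\xi,D}(z)=(DP_C)\big(\xi,\xi(z),x(z)\big).$$

Suppose that all of the $\lambda_{\xi,D}$ vanish at $p$. Then, for each $\xi$, the derivative of the form $P_C(\xi,\cdot,\cdot)$ in the direction $(\xi(p),x(p))$ is identically zero. Thus $C+p=C$. As $\operatorname{Sing}C=\{\mathbf 0\}$, we get $p=\mathbf 0$.

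We may therefore choose pairs $(\xi_i,D_i)$, $1\leqslant i\leqslant N$, whose linear forms $\lambda_i$ are independent. The corresponding equations $h_i=0$ define a holomorphic curve $z=\sigma(t)$. Replacing $z$ by $z-\sigma(t)$, we assume that $\sigma=\mathbf 0$. This says that
$$(D_iP_{d-1,b})(\xi_i,\cdot,\cdot)=0\quad\text{for all }i\text{ and }b.\tag{$**$}$$

There are now two cases.

*Case 1: $P_{k,b}=0$ whenever $k<d$.*

Then $(*)$ is holomorphic in $(r,t)$ near $(0,0)$. It defines cycles $Z_{r,t}$ with $Z_{0,0}=C$, and $Z_{0,t}$ is the tangent cone cycle of $X_t$ at the origin. In particular, $X_t$ has multiplicity $d$ there.

By Lemma 1.3.iii, the $Z_{r,t}$ form a smooth holomorphic family near the unit sphere. So $X_t-\{\mathbf 0\}$ is smooth near the origin, uniformly in $t$. Slices $z_i=\text{constant}\neq0$ of this family give charts for the blow-up of $\mathcal X$ along the $t$-axis, with exceptional divisor $r=0$. Thus the blow-up and its exceptional divisor are smooth over the $t$-line, and each $(X_t,\mathbf 0)$ is ordinary.

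At a point $(rz,t)$ with $|z|=1$, the tangent space of $\mathcal X$ is spanned by $T_zZ_{r,t}\times\{0\}$ and a vector $(rw,1)$, with $w$ bounded. As $(r,t)\to(0,0)$ and $z\to z_0$, it tends to $T_{z_0}C\times\mathbb C$. This space contains $(z_0,0)$ and the $t$-axis, and so contains every limit of secants joining these points to the axis. Hence the Whitney conditions hold at the origin. The same argument applies at nearby points of the axis, and we have 2).

*Case 2: $P_{k,b}\neq0$ for some $k<d$.*

We show that 1) fails. Let
$$\rho=\min\left\{\frac b{d-k}:\ k<d,\ P_{k,b}\neq0\right\}>0.$$
Take $t$ real and positive, put $r=t^\rho$ in $(*)$, and let $t\to0$. By Lemma 1.3.i, the cycles $t^{-\rho}X_t$ converge to an algebraic cycle $W$, with
$$P_W=P_C+\sum_{k<d,\ b=\rho(d-k)}P_{k,b}\ \neq\ P_C.$$
The cycles $sW$ tend to $C$ as $s\to0$, so the closure of $W$ cuts out the cycle $Y$ on $H_\infty$. By Lemma 1.4, $W$ is reduced, irreducible, and smooth at infinity.

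The variety $W$ is not a cone. If it were a cone with vertex $p$, then $W=C+p$, and so
$$(D_iP_W)\big(\xi_i,\xi_i(z),x(z)\big)=\lambda_i(z-p).$$
By $(**)$, the left-hand side is $\lambda_i(z)$. This would force $p=\mathbf 0$ and $P_W=P_C$.

By Theorem 2.2, there are $m\geqslant1$ and a class $\alpha\in H^m(W)$ which is non-zero on $W-\operatorname{Sing}W$. It remains to carry $\alpha$ to the nearby fiber.

If $r_j\to0$, $t_j\to0$ and $|t_j|^\rho/r_j\to0$, then $(*)$ shows that $r_j^{-1}X_{t_j}\to C$. Near the unit sphere this convergence is $C^\infty$, and $C$ is transverse to that sphere. It follows that there are $R$ and $\epsilon$ such that, for small $t$, the fiber $X_t$ is smooth and transverse to the spheres about the origin throughout the region $R|t|^\rho\leqslant|z|\leqslant\epsilon$. For small $t>0$, the nearby fiber is therefore homotopy equivalent to
$$G_t=(t^{-\rho}X_t)\cap B_R.$$
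Enlarging $R$, we also assume that $W$ is smooth and transverse to the spheres in the region $|z|\geqslant R$.

Let $\mathcal N$ be a union of small disjoint closed Milnor balls about the singular points of $W$, and put
$$K=(W\cap B_R)-\operatorname{int}\mathcal N,\qquad K_t=G_t-\operatorname{int}\mathcal N.$$
The compact manifold $K$ is a deformation retract of $W-\operatorname{Sing}W$, so $\alpha|_K\neq0$. The components of $W\cap\mathcal N$ are contractible, so $\alpha|_K$ comes from $H^m(K,K\cap\mathcal N)$.

By Lemma 1.3.ii, the pairs $(K,K\cap\mathcal N)$ and $(K_t,K_t\cap\mathcal N)$ are diffeomorphic for small $t$. By excision, we obtain a class in
$$H^m(G_t,G_t\cap\mathcal N)\cong H^m(K_t,K_t\cap\mathcal N)$$
whose image in $H^m(K_t)$ is non-zero. That map factors through $H^m(G_t)$. Hence $H^m(G_t)\neq0$, and 1) fails. ∎

Recall from [FdB-K] that a proper map to a disk is a *homology fiber bundle* if the disk is covered by open sets $U$ such that the inclusion of each fiber over $U$ into the preimage of $U$ is a homology isomorphism.

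**Corollary 2.5.** *Let $f:X\to\Delta$ be a proper flat map from a reduced, pure-dimensional complex space to a disk. Suppose that every singular point of $f^{-1}(0)$ is an ordinary multiple point, and that $f$ is a homology fiber bundle with $\mathbb Z$ or $\mathbb Z/2$ coefficients.*

*Then, near $0$, $f$ is a topological fiber bundle, and the number and multiplicities of the singular points of its fibers are constant. In particular, if the general fiber is smooth, then so is $f^{-1}(0)$.*

*Proof.* The integral hypothesis implies the mod $2$ hypothesis. The vanishing cycles of $f$ along $f^{-1}(0)$ are supported on a finite set, and their hypercohomology is zero. So each stalk is zero, and Theorem 2.4 applies at every singular point. Now use Thom's first isotopy lemma. ∎

Fernandes and Sampaio [F-S] show that an algebraic set which is bi-Lipschitz homeomorphic to $\mathbb C^n$ is an affine subspace. Corollary 2.3 extends this to cones.

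**Corollary 2.6.** *Let $W\subseteq\mathbb C^N$ be a pure-dimensional algebraic set. Suppose that, in the outer metric, $W$ is bi-Lipschitz homeomorphic to the affine cone over a connected projective manifold. Then $W$ is a cone.*

*Proof.* Let $V$ be the closure of $W$. By [FdB-F-S], the homeomorphism induces a bi-Lipschitz homeomorphism of the tangent cones at infinity, which fixes the origin and preserves the relative multiplicities of their components. For $W$, these multiplicities are the coefficients of $V\cdot H_\infty$. By [S], a complex analytic germ which is bi-Lipschitz homeomorphic to a smooth germ is smooth.

Hence $V\cdot H_\infty$ is a connected manifold with coefficient $1$. As $W$ is contractible, Lemma 1.4 and Corollary 2.3 apply. ∎

## §3. Examples

Let $V\subseteq\mathbb P^N$ be a connected, non-linear projective manifold of dimension $n\geqslant2$, transverse to $H_\infty$. Take $\mathcal X$ to be the affine cone over $V$, and $t$ to be the equation of $H_\infty$. This is a smoothing of an ordinary multiple point, and its nearby fiber is homotopy equivalent to $W=V-H_\infty$. Our first two examples are classical smoothings of this kind.

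*Example 3.1.* The prime $2$ cannot be replaced by any other. Let $V$ be $\mathbb P^n$, embedded by quadrics. Then $W$ is the complement of a smooth quadric, and is homotopy equivalent to $\mathbb{RP}^n$.

If $n$ is even, the nearby fiber is acyclic over every field of characteristic different from $2$, yet the multiplicity drops from $2^n$ to $1$. For $n=2$, this is Pinkham's smoothing of the cone over the rational normal quartic [P].

*Example 3.2.* The middle degree does not suffice. Let $V$ be the Segre variety $\mathbb P^1\times\mathbb P^{n-1}$, whose defect is $n-2$. Then $W$ is a bundle of affine spaces over $\mathbb P^1$. Its only reduced cohomology is in degree $2=n-\delta$, the degree given by Theorem 2.2.

*Example 3.3.* The connectedness of $Y$ is needed. Write $\mathbb C^6=\Pi_1\oplus\Pi_2\oplus\Pi_3$, where the $\Pi_i$ are planes, and choose $\mathbf 0\neq p\in\Pi_2$. Put
$$X_t=\Pi_1\cup\Pi_2\cup(\Pi_3+tp).$$
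Here $Y$ consists of three disjoint lines. For $t\neq0$, the nearby fiber is contractible, but the triple point has split into two double points.

*Example 3.4.* The smoothness of $Y$ is needed. The Briançon–Speder family $x^5+txy^6+y^7z+z^{15}$ is topologically trivial but not Whitney equisingular [B-S]. The curves parameterized by $\tau\mapsto(\tau^2,\tau^3,t\tau)$ form a topologically trivial family in which the multiplicity drops from $2$ to $1$.

## §4. Concluding Remarks

For an ordinary multiple point, the mod $2$ cohomology of the nearby fiber detects every failure of equisingularity. No depth or duality hypothesis on the singularity is needed, because the detecting class is supported on the smooth part of the fiber.

We do not know whether an arbitrary isolated singularity can have a $\mathbb Z$-acyclic smoothing when the special fiber is reduced and singular. For cones over manifolds with a merely ample polarization, that question is closely tied to Fujita's conjecture on compactifications of homology cells; see [L-P]. Our argument does not reach that case, since it needs a pencil which contains the divisor at infinity.
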